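\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[Shifted subgroups and quadratic residues modulo almost all primes]{Intersections of shifted multiplicative subgroups\\ and patterns of quadratic residues modulo almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

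\begin{document}

\begin{abstract}
We improve two classical estimates over $\F_p$ by a power, for almost all primes $p$. First, we show that every multiplicative subgroup $G$ meets each of its nontrivial additive shifts in $O(|G|^{3/5}\sqrt{\log p}+|G|^2/p)$ elements. This lowers the exponent $2/3$ of Garc\'ia and Voloch and gives a new bound for the number of points on Fermat curves. Second, we show that every pattern of at most $(2/3-\eta)\log_2p$ consecutive Legendre symbols occurs with the expected frequency, whereas Weil's bound stops at $\frac12\log_2p$. Both proofs use a form of Stepanov's method in which a single auxiliary polynomial with integer coefficients serves many primes at once.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $p$ denotes a prime and $G$ a subgroup of $\F_p^*$. A basic measure of the additive structure of $G$ is the size of $G\cap(G+\lambda)$, where $\lambda\in\F_p^*$. One expects this size to be $O(|G|^2/p+p^{o(1)})$, as for a random set. Weil's bound \cite{W48} shows that it equals $|G|^2/p+O(\sqrt p)$, which confirms the expectation when $|G|\geq p^{3/4}$. For smaller subgroups, Garc\'ia and Voloch \cite{GV88} proved in 1988 a bound which, together with Weil's, gives
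\begin{equation}\label{eq:GV}
|G\cap(G+\lambda)|\ll |G|^{2/3}+\frac{|G|^2}{p}.
\end{equation}
Heath-Brown and Konyagin \cite{HBK00} derived this by Stepanov's method, Mattarei \cite{M07} improved the constant, and Corvaja and Zannier \cite{CZ13} extended it to other curves. Inequality~\eqref{eq:GV} also follows from the Szemer\'edi--Trotter theorem over $\F_p$, recently proved by Lewko \cite{L26}. All of these approaches lead to the exponent $2/3$, and lowering it is a well-known open problem. Our first result lowers it for almost all primes, simultaneously for all subgroups, cosets, and shifts.

\begin{theorem}\label{thm:subgroup}
Let $X\geq2$ and $\Lambda\geq1$. For all but $O(\Lambda^{-5}X\log X)$ primes $p\leq X$, we have
\[
|\alpha G\cap(\beta G+\lambda)|\ll \Lambda|G|^{3/5}+\frac{|G|^2}{p}
\]
for every subgroup $G$ of $\F_p^*$ and all $\alpha,\beta,\lambda\in\F_p^*$. The implied constants are absolute.
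\end{theorem}

The choice $\Lambda=\sqrt{\log X}$ leaves $o(\pi(X))$ exceptions. We do not know how to remove the exceptional set, so the problem of improving inequality~\eqref{eq:GV} for \emph{every} prime remains open. For small subgroups, better bounds for almost all primes can be obtained by taking norms of cyclotomic integers, in the manner of \cite{KS99}. That argument loses to inequality~\eqref{eq:GV} well before $|G|$ reaches $\sqrt p$.

The limitation of Stepanov's method \cite{S69} lies in showing that the auxiliary polynomial stays nonzero after high powers of $x$ are substituted for its variables. We work with degrees for which this can fail. However, we construct the polynomial over $\Z$, with small coefficients and independently of $p$. If the substitution kills it modulo $p$, then it kills all its derivatives too. The resulting common zeros force a large power of $p$ to divide a fixed nonzero determinant, and this can happen for only a few primes.

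Several ingredients have precedents. The polynomial used for Theorem~\ref{thm:subgroup} has the shape of the one in \cite{HBK00}. Drawing conclusions from an auxiliary polynomial that vanishes identically is the idea of the reverse Stepanov method of Cochrane, Cochrane, and Spencer \cite{CCS26}. Cochrane \cite{C26} differentiated such identities to improve the bound of Hanson and Petridis \cite{HP21} for Paley cliques. The passage from common zeros modulo $p$ to divisibility of an eliminant appears, for instance, in \cite{DOSS19,GGIS09}. Our treatment of common zeros in characteristic zero follows the pattern of zero estimates in transcendence theory \cite{P86}.

\subsection{Points on Fermat curves}
Let $d\mid(p-1)$ and $a,b\in\F_p^*$. Weil's bound shows that the curve $ax^d+by^d=1$ has $O(p+d^2\sqrt p)$ points over $\F_p$, and the Garc\'ia--Voloch bound gives $O(p+d^{4/3}p^{2/3})$. If $G$ is the group of $d$-th powers in $\F_p^*$, then the number of points with $xy\neq0$ is $d^2|aG\cap(1-bG)|$. Hence Theorem~\ref{thm:subgroup} has the following consequence.

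\begin{corollary}\label{cor:Fermat}
For almost all primes $p$, for every $d\mid(p-1)$ and all $a,b\in\F_p^*$, we have
\[
\#\{(x,y)\in\F_p^2: ax^d+by^d=1\}\ll p+d^{7/5}p^{3/5}\sqrt{\log p}.
\]
\end{corollary}

For fixed $\eta>0$, this saves a power of $p$ over both earlier bounds when $p^{1/4+\eta}\leq d\leq p^{1-\eta}$. In particular, the expected bound $O(p)$ holds for $d\leq p^{2/7-\eta}$, while the earlier bounds give it for $d\ll p^{1/4}$.

\subsection{Patterns of quadratic residues}
For $\eps=(\eps_1,\ldots,\eps_k)\in\{\pm1\}^k$, put
\[
A_p(\eps)=\bigg\{a\in\F_p:\bigg(\frac{a+i}{p}\bigg)=\eps_i\text{ for }1\leq i\leq k\bigg\}.
\]
We say that the pattern $\eps$ \emph{occurs modulo $p$} if this set is nonempty. The study of $|A_p(\eps)|$ for $k\geq4$ goes back to Davenport \cite{D31}. Weil's bound yields
\begin{equation}\label{eq:Weil}
|A_p(\eps)|=\frac{p}{2^k}+O(k\sqrt p);
\end{equation}
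see Peralta \cite{P92}, and see Mauduit and S\'ark\"ozy \cite{MS97} for the connection with pseudorandom sequences. Thus all patterns of length at most $(1/2-\eta)\log_2p$ are equidistributed. A random model suggests that $1/2$ can be replaced by $1$. To the best of our knowledge, no constant above $1/2$ was known for almost all primes, even for the assertion that every pattern occurs. We reach $2/3$.

\begin{theorem}\label{thm:pattern}
Fix $0<\eta<1/6$. For all but $O_\eta(X^{1-\eta})$ primes $p\leq X$, we have
\[
|A_p(\eps)|=\big(1+O_\eta(p^{-\eta/10})\big)\frac{p}{2^k}
\]
for every $k\leq(2/3-\eta)\log_2p$ and every $\eps\in\{\pm1\}^k$.
\end{theorem}

For the occurrence of patterns, we can be more precise.

\begin{theorem}\label{thm:occur}\leavevmode
\begin{enumerate}
\item[\textup{(1)}] For almost all primes $p$, every pattern of length at most $\frac23\log_2p-4\log_2\log p$ occurs modulo $p$. In particular, there is a run of at least $(2/3-o(1))\log_2p$ consecutive quadratic residues.
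\item[\textup{(2)}] For $k\geq2$, there are $O(k^{9/2}2^{3k/2})$ primes modulo which some pattern of length $k$ does not occur.
\end{enumerate}
\end{theorem}

In part (2), the bound supplied by equation~\eqref{eq:Weil} is $O(k4^k)$.

\medskip
\textbf{Notations.} Constants implied by $O$ and $\ll$ are absolute unless a subscript is shown. ``Almost all primes'' refers to a set of relative density one, and $\log_2$ is the logarithm to base $2$. For a polynomial $F$ over $\Z$ in any number of variables, $\|F\|$ is the sum of the absolute values of its coefficients. The letter $w$ is an indeterminate, and
\[
K_0=\Q(w),\qquad K_p=\F_p(w),\qquad \cO_p=\Z[w]_{(p)}.
\]
Thus $\cO_p$ is a discrete valuation ring with uniformizer $p$, fraction field $K_0$, and residue field $K_p$. The two fibers of a scheme $Y$ over $\cO_p$ are written $Y_0$ and $Y_p$. For $\ell\in\{0,p\}$, the degree of a closed point of $Y_\ell$ is the degree of its residue field over $K_\ell$.

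\medskip
\textbf{Structure of the paper.} Section~\ref{sec:background} collects standard tools. Section~\ref{sec:reduction} bounds the set of primes at which a system of equations acquires new solutions. We prove Theorem~\ref{thm:subgroup} in Section~\ref{sec:subgroup}, and Theorems~\ref{thm:pattern} and~\ref{thm:occur} in Section~\ref{sec:pattern}.

\section{Background}\label{sec:background}

\subsection{Stepanov's method}
The method bounds the size of a set by comparing the degree of a nonzero polynomial with its order of vanishing on that set. Our multiplicities will be smaller than $p$, so ordinary derivatives detect them.

\begin{lemma}\label{lem:mult}
Let $g,h\in\F_p[x]$, let $a\in\F_p$ satisfy $h(a)\neq0$, and let $J\leq p$. If $(h\partial_x)^jg$ vanishes at $a$ for $0\leq j<J$, then $(x-a)^J\mid g$.
\end{lemma}
\begin{proof}
If $g=(x-a)^\mu g_1$ with $g_1(a)\neq0$ and $\mu<J$, then the value of $(h\partial_x)^\mu g$ at $a$ is $\mu!\,h(a)^\mu g_1(a)\neq0$.
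\end{proof}

\subsection{Siegel's lemma}
The coefficients of our auxiliary polynomials are controlled as follows.

\begin{lemma}[{\cite[Lemma 2.9.1]{BG06}}]\label{lem:Siegel}
Consider at most $r$ homogeneous linear equations in $n>r$ unknowns, with integer coefficients of absolute value at most $C$, where $C\geq1$. They have a nonzero integer solution whose entries have absolute value at most $(nC)^{r/(n-r)}$.
\end{lemma}

\subsection{The Garc\'ia--Voloch bound for cosets}
Lewko \cite[Theorem 1]{L26} proved that $m$ points and $n$ lines in $\F_p^2$ have at most $3(mn)^{2/3}+m+n+mn/p$ incidences. Apply this to the points of $\alpha G\times\beta G$ and the lines $gx-hy=\lambda$ with $g,h\in G$. Each line contains exactly $|\alpha G\cap(\beta G+\lambda)|$ of the points, so for all $\alpha,\beta,\lambda\in\F_p^*$,
\begin{equation}\label{eq:GVcoset}
|\alpha G\cap(\beta G+\lambda)|\leq3|G|^{2/3}+2+\frac{|G|^2}{p}.
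\end{equation}

\section{Preliminary estimates for reductions modulo primes}\label{sec:reduction}

\subsection{Ranks of matrices}
A matrix with small entries cannot lose much rank modulo many primes.

\begin{lemma}\label{lem:rank}
Consider a matrix over $\Z[w]$ with $n$ rows. Suppose that in each column the norms $\|\cdot\|$ of the entries have sum at most $e^H$, where $H\geq0$. If $c_\ell$ is the dimension of its cokernel over $K_\ell$, then $c_p\geq c_0$ for each $p$, and
\[
\sum_p(c_p-c_0)\log p\leq nH.
\]
\end{lemma}
\begin{proof}
The rank over $K_0$ is $r=n-c_0$, and it cannot increase under reduction. Let $\Delta\in\Z[w]$ be a nonzero $r\times r$ minor. Expanding the determinant gives $\|\Delta\|\leq e^{nH}$. The corresponding submatrix has corank at least $c_p-c_0$ over $K_p$, so its Smith normal form over $\cO_p$ shows that $p^{c_p-c_0}$ divides every coefficient of $\Delta$.
\end{proof}

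\subsection{Common zeros and cokernels}
The next proposition turns a new common zero modulo $p$ into a loss of rank.

\begin{proposition}\label{prop:jump}
Let $Y$ be a smooth projective scheme over $\cO_p$ with geometrically integral fibers of dimension $n\in\{1,2\}$. Let $\cL$ be a line bundle on $Y$ with $H^i(Y_\ell,\cL^j)=0$ for $i,j\geq1$ and $\ell\in\{0,p\}$. Let $Z$ be the scheme of common zeros of $g_1,\ldots,g_r\in H^0(Y,\cL)$, and let $c_\ell$ be the dimension of the cokernel of
\begin{equation}\label{eq:map}
H^0(Y_\ell,\cL^3)^r\longrightarrow H^0(Y_\ell,\cL^4),\qquad (h_1,\ldots,h_r)\longmapsto\sum_i h_ig_i.
\end{equation}
Suppose that $Z_p$ is finite. Then $Z_0$ is finite, and for each point $P\in Z_p$ at least one of the following holds:
\begin{enumerate}
\item[\textup{(a)}] $P$ lies in the closure of a point $R\in Z_0$ with $\deg R\geq\deg P$;
\item[\textup{(b)}] $c_p-c_0\geq\deg P$.
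\end{enumerate}
\end{proposition}
\begin{proof}
The scheme $Z$ is proper over $\cO_p$, so $Z_0$ is finite by upper semicontinuity of the fiber dimension. Hence $Z=\Spec S$ for a finite $\cO_p$-algebra $S$.

We first show that $c_\ell=\dim_{K_\ell}(S\otimes K_\ell)$. Since $K_\ell$ is infinite and $Z_\ell$ is finite, there are $n$ linear combinations of the $g_i$ whose scheme of common zeros $W\subset Y_\ell$ is finite. Twist their Koszul resolution of $\cO_W$ by $\cL^j$, where $j\in\{3,4\}$. Its terms are sums of positive powers of $\cL$, so they have no higher cohomology. Therefore
\[
H^0(Y_\ell,\cL^{j-1})^n\longrightarrow H^0(Y_\ell,\cL^j)\longrightarrow H^0(W,\cL^j)\longrightarrow0
\]
is exact. It follows that the map~\eqref{eq:map} has the same cokernel as $H^0(W,\cL^3)^r\to H^0(W,\cL^4)$. As $W$ is finite and contains $Z_\ell$, this cokernel is $H^0(Z_\ell,\cL^4)$, which has the claimed dimension.

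Let $S'$ be the quotient of $S$ by its torsion. Then $S'$ is free of rank $c_0$, and $\Spec S'$ is the closure of $Z_0$. If $P\notin\Spec S'$, the surjection $S/pS\to S'/pS'$ kills the local factor of $S/pS$ at $P$, and (b) follows. Otherwise $P$ lies in the closure of some $R\in Z_0$. The coordinate ring of this closure is free of rank $\deg R$ and maps onto the residue field of $P$, which gives (a).
\end{proof}

\section{Intersections of shifted multiplicative subgroups}\label{sec:subgroup}

In the first two subsections, $Q,d,M$ are positive integers satisfying
\begin{equation}\label{eq:parameters}
7\leq M\leq d,\qquad dM^2\leq Q.
\end{equation}
We consider primes $p>Q$ with $p\equiv1\pmod d$. We put $t=(p-1)/d$ and let $G$ be the subgroup of order $t$. Note that $t\geq Q/d\geq M^2$. For $\xi=(\xi_1,\xi_2)\in(\F_p^*)^2$, define a ring homomorphism
\[
\varphi=\varphi_{p,\xi}:\Z[x,w,z]\to\F_p[x],\qquad x\mapsto x,\quad w\mapsto(x/\xi_1)^t,\quad z\mapsto\big((x-1)/\xi_2\big)^t.
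\]
We use the derivation
\[
D=d\,x(x-1)\partial_x-(x-1)w\partial_w-xz\partial_z,
\]
which does not depend on $p$ or $\xi$. Since $dt=-1$ in $\F_p$, we have
\begin{equation}\label{eq:compatible}
\varphi(Dg)=d\,x(x-1)\,\partial_x\varphi(g).
\end{equation}
The operator $D$ raises the degree in $x$ by at most one and does not raise the degrees in $w$ and $z$. If $\deg_xg\leq3M^2$ and $\deg_wg,\deg_zg<M$, then
\begin{equation}\label{eq:normD}
\|Dg\|\leq(6dM^2+3M)\|g\|\leq9Q\|g\|.
\end{equation}

\subsection{An auxiliary polynomial over the integers}

\begin{proposition}\label{prop:aux}
There is a nonzero $F\in\Z[x,w,z]$ with
\begin{equation}\label{eq:size}
\deg_xF<M^2,\qquad \deg_wF,\ \deg_zF<M,\qquad \log\|F\|\ll M^2\log Q,
\end{equation}
such that $|\xi_1G\cap(\xi_2G+1)|\leq10t/M$ for all $p$ and $\xi$ with $\varphi_{p,\xi}(F)\neq0$.
\end{proposition}
\begin{proof}
Let $J=\lfloor M^2/4\rfloor$, so that $J\geq M^2/5$. We impose the identities
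\[
(D^jF)(x,1,1)=0,\qquad 0\leq j<J.
\]
They amount to at most $J(M^2+J)<M^4/2$ linear equations in the $M^4$ coefficients of $F$. By inequality~\eqref{eq:normD}, the coefficients of these equations are at most $(9Q)^J$ in absolute value. Lemma~\ref{lem:Siegel} provides a nonzero solution satisfying~\eqref{eq:size}.

Let $a\in\xi_1G\cap(\xi_2G+1)$. Then $a\neq0,1$, and both $\varphi(w)$ and $\varphi(z)$ equal $1$ at $a$. By equation~\eqref{eq:compatible} and Lemma~\ref{lem:mult}, we have $(x-a)^J\mid\varphi(F)$. Since $\deg\varphi(F)<M^2+2(M-1)t\leq2Mt$, there are at most $2Mt/J\leq10t/M$ such elements $a$ when $\varphi(F)\neq0$.
\end{proof}

\subsection{Primes at which the auxiliary polynomial vanishes}
We first determine the possible common factors of a polynomial and its derivatives.

\begin{lemma}\label{lem:factor}
Let $F\in\F_p[x,w,z]$ be nonzero and satisfy the degree bounds in~\eqref{eq:size}. If an irreducible polynomial $H$ divides $D^jF$ for $0\leq j\leq M^2$, then $H$ is a scalar multiple of $x$, $x-1$, $w$, or $z$.
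\end{lemma}
\begin{proof}
Write $F=H^\mu F_1$ with $H\nmid F_1$. Then $1\leq\mu<M^2<p$ and $D^\mu F\equiv\mu!\,(DH)^\mu F_1\pmod H$. Thus $DH=\kappa H$ for a polynomial $\kappa$, and comparing degrees in $w$ and $z$ shows that $\kappa\in\F_p[x]$. Write $H=\sum c_{ij}(x)w^iz^j$. Each nonzero $c_{ij}$ satisfies
\[
d\,\frac{c_{ij}'}{c_{ij}}=\frac ix+\frac j{x-1}+\frac{\kappa}{x(x-1)}.
\]
Suppose that $c_{ij}$ and $c_{rs}$ are both nonzero. Subtracting the two equations and taking residues, we obtain
\[
d\ord_0(c_{ij}/c_{rs})\equiv i-r,\qquad d\ord_1(c_{ij}/c_{rs})\equiv j-s\pmod p.
\]
In each congruence the two sides differ by at most $d(M^2-1)+M-1<dM^2<p$, so they are equal as integers. Then $d$ divides $i-r$ and $j-s$, and $M\leq d$ forces $(i,j)=(r,s)$.

Hence $H=c(x)w^iz^j$. Being irreducible, $H$ is a scalar multiple of $w$ or $z$, or else lies in $\F_p[x]$. In the last case $H$ is separable and divides $x(x-1)H'$, so it divides $x(x-1)$.
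\end{proof}

\begin{proposition}\label{prop:bad}
Let $F\in\Z[x,w,z]$ be nonzero and satisfy~\eqref{eq:size}. The number of primes $p>Q$ with $p\equiv1\pmod d$ such that $\varphi_{p,\xi}(F)=0$ for some $\xi$ is $O(dM^5/Q+M^2)$.
\end{proposition}
\begin{proof}
Removing a factor $x$, $x-1$, or $z$ from $F$ does not affect the condition $\varphi(F)=0$. Division by $x$ or $z$ preserves $\|F\|$. Each of the fewer than $M^2$ divisions by $x-1$ multiplies it by at most $M^2$. So we may assume that none of $x$, $x-1$, $z$ divides $F$.

Choose a nonzero coefficient from each of $F|_{x=0}$, $F|_{x=1}$, $F|_{z=0}$, and the leading coefficients of $F$ with respect to $x$ and to $z$. These five integers have $O(M^2)$ prime divisors larger than $Q$, and we discard those primes. Let $p$ be a remaining prime, with $\varphi(F)=0$ for some $\xi$.

Put $a=\deg_xF$, $b=\deg_zF$, and $s=2M^2$. Let $Y=\PP^1\times\PP^1$ over $\cO_p$, with affine coordinates $x,z$, and let $\cL=\cO(a+s,b)$. Positive powers of $\cL$ have no higher cohomology on either fiber. Let $Z$ be the scheme cut out by the sections
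\begin{equation}\label{eq:sections}
x^sF,\ F,\ DF,\ \ldots,\ D^sF
\end{equation}
of $\cL$. Let $Z'\supset Z$ be the scheme cut out by $x^sF$ and the $D^jF$ with $0\leq j\leq M^2$.

\emph{Step 1: the schemes $Z$ and $Z'$ have finite fibers.} By the choice of $p$, the section $x^sF$ does not vanish identically on the line $x=\infty$ of $Y_p$, and $F$ does not vanish identically on the line $z=\infty$. Any other curve in $Z'_p$ would give, by Gauss's lemma, an irreducible $H\in\F_p[x,w,z]\setminus\F_p[w]$ dividing $D^jF$ for all $j\leq M^2$. Lemma~\ref{lem:factor} and the choice of $p$ exclude this. So $Z'_p$ is finite, and $Z'_0$ is finite by Proposition~\ref{prop:jump}. Moreover, $Z'_0$ lies in a finite intersection of two divisors of $\cL$. By B\'ezout's theorem,
\begin{equation}\label{eq:Bezout}
\dim_{K_0}H^0(Z_0',\cO)\leq2(a+s)b<6M^3.
\end{equation}

\emph{Step 2: the fiber $Z_p$ has a point of degree $t$.} The map $\varphi$ induces a surjection $K_p[x,z]\to\F_p(x)$ which carries $K_p$ onto $\F_p(x^t)$. Its kernel is a closed point $P$ of degree $t$. By equation~\eqref{eq:compatible}, we have $\varphi(D^jF)=0$ for every $j$. Thus $P\in Z_p$.

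\emph{Step 3: alternative \textup{(a)} of Proposition~\ref{prop:jump} is impossible.} Suppose that $P$ lies in the closure of $R\in Z_0$, with $\deg R\geq t$. Then $R$ lies in the affine chart, and
\begin{equation}\label{eq:specialize}
\varphi(h)=0\quad\text{for every }h\in\Z[x,w,z]\text{ vanishing at }R.
\end{equation}
In particular, $x-1$ does not vanish at $R$. The derivation $D$ extends to the local ring of $Y_0$ at $R$. Let $\fm$ be the maximal ideal of this ring.

\emph{Case 1.} $D\fm\subset\fm$. Then $D$ induces a derivation of the residue field of $R$, and it is nonzero because $Dw=-(x-1)w$. This field has transcendence degree one over $\Q$, so the constants of the derivation are algebraic over $\Q$. Since $D(xw^d)=0$, there is a primitive polynomial $q$ over $\Z$ such that $q(xw^d)$ vanishes at $R$. But $\varphi(xw^d)=x^p$, so~\eqref{eq:specialize} gives $q(x^p)=0$ in $\F_p[x]$. This contradicts the primitivity of $q$.

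\emph{Case 2.} There is $g\in\fm$ with $Dg\notin\fm$. Put $\mu=M^2$, and let $I=(F,DF,\ldots,D^\mu F)$ be the local ideal of $Z'_0$ at $R$. Since $R\in Z_0$, we have $D^jF\in\fm$ for $j\leq2\mu$, and the product rule gives $D^\mu I\subset\fm$. On the other hand,
\[
D^\mu(g^\mu)\equiv\mu!\,(Dg)^\mu\not\equiv0\pmod\fm.
\]
Hence $\fm^\mu\not\subset I$, and the local ring of $Z'_0$ at $R$ has length greater than $M^2$. Inequality~\eqref{eq:Bezout} now gives $\deg R<6M<M^2\leq t$, a contradiction.

\emph{Step 4: counting the primes.} We have shown that $c_p-c_0\geq t\geq Q/d$ for the map~\eqref{eq:map} attached to the sections~\eqref{eq:sections}. In the bases of monomials in $x$ and $z$, this map is given by a matrix over $\Z[w]$ that does not depend on $p$ or $\xi$. It has $O(M^3)$ rows. By inequality~\eqref{eq:normD}, the norms of the entries in any column have sum at most $(9Q)^s\|F\|=e^{O(M^2\log Q)}$. Lemma~\ref{lem:rank} yields
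\[
\sum_p\frac Qd\log p\ll M^5\log Q,
\]
where $p$ runs over the primes under consideration. So there are $O(dM^5/Q)$ of them.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:subgroup}}
After dividing by $\lambda$, it suffices to bound the size of $A=\xi_1G\cap(\xi_2G+1)$. Let $Q$ be a power of two, and consider primes $Q<p\leq2Q$. For each positive integer $d<2Q$, set
\[
T=\frac Qd,\qquad M=\big\lfloor\min\{d,\ T^{2/5}/\Lambda\}\big\rfloor.
\]
If $G$ has index $d$, its order $t$ satisfies $T\leq t<2T$. Therefore
\[
\frac{t}{M+1}\leq\frac td+\frac{\Lambda t}{T^{2/5}}\ll\frac{t^2}{p}+\Lambda t^{3/5},
\]
and it is enough to prove that $|A|\ll t/(M+1)+t^2/p$.

If $M\leq6$, this follows from $|A|\leq t$. If $M\geq7$ and $M^3\leq T$, then $t^{2/3}\leq t/M$, and it follows from inequality~\eqref{eq:GVcoset}. Suppose finally that $M\geq7$ and $M^3>T$. Then~\eqref{eq:parameters} holds. By Propositions~\ref{prop:aux} and~\ref{prop:bad}, we have $|A|\leq10t/M$ for all $\xi$, outside a set of primes of size
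\[
\ll\frac{M^5}{T}+M^2\ll\frac{M^5}{T}\leq\frac{Q}{d\Lambda^5}.
\]
Summing over $d<2Q$, and then over the powers of two $Q<X$, we obtain $O(\Lambda^{-5}X\log X)$ exceptional primes. \qed

\section{Patterns of quadratic residues}\label{sec:pattern}

We deduce Theorems~\ref{thm:pattern} and~\ref{thm:occur} from the following statement.

\begin{theorem}\label{thm:precise}
Let $k\geq2$ and $m\geq4k$ be integers, and let $Q\geq2^{k+1}m^3$. For all but $O(m^98^k/Q+m^42^k)$ primes $p>Q$, every $\eps\in\{\pm1\}^k$ satisfies
\[
\bigg||A_p(\eps)|-\frac p{2^k}\bigg|\leq\frac{3k}{m}\cdot\frac p{2^k}.
\]
\end{theorem}

Fix $k,m,Q$ as above, and put $N=2^k$ and $E=m^3N$. All primes considered below exceed $Q\geq2E$. We work in the ring
\[
B=\Z[w,x,v_1,\ldots,v_k]\big/\big(v_i^2-(w+i)(x+i):1\leq i\leq k\big).
\]
It is free over $\Z[w,x]$ with basis $v_S=\prod_{i\in S}v_i$, where $S\subset\{1,\ldots,k\}$. Degrees and norms of elements of $B$ refer to their expansions in this basis. Let $f=\prod_{i=1}^k(x+i)$. In this section, $D$ is the derivation of $B$ given by
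\[
Dw=0,\qquad Dx=2f,\qquad Dv_i=\frac{f}{x+i}\,v_i.
\]
It preserves each $\Z[x]v_S$, does not raise $\deg_w$, and raises $\deg_x$ by at most $k-1$. Since $\|f\|=(k+1)!$, we have
\begin{equation}\label{eq:normD2}
\|Dg\|\leq(2mE+k)(k+1)!\,\|g\|\leq e^{O(m^2)}\|g\|\qquad\text{if }\deg_xg\leq mE.
\end{equation}
We use two ring homomorphisms, both fixing $x$:
\begin{align*}
\psi:B&\to\Z[x], & w&\mapsto x, & v_i&\mapsto x+i;\\
\varphi=\varphi_{p,\eps}:B&\to\F_p[x], & w&\mapsto x^p, & v_i&\mapsto\eps_i(x+i)^{(p+1)/2}.
\end{align*}
Checking on generators, we find that $\varphi(Dg)=2f\,\partial_x\varphi(g)$. By Euler's criterion, $\varphi(g)$ and $\psi(g)$ take the same value in $\F_p$ at each point of $A_p(\eps)$.

\subsection{Auxiliary polynomials for the upper and lower bounds}
For the upper bound we make the elements of $A_p(\eps)$ zeros of high order. For the lower bound we make them the only poles of a function that decays rapidly at infinity.

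\begin{proposition}\label{prop:aux2}
There are nonzero $F_+,F_-\in B$ with $\deg_xF_\pm\leq2E$ and $\log\|F_\pm\|\ll mE$, such that for all $p>Q$ and all $\eps$:
\begin{enumerate}
\item[\textup{(1)}] if $\varphi_{p,\eps}(F_+)\neq0$, then $|A_p(\eps)|\leq\dfrac{m+k}{m-2}\cdot\dfrac pN$;
\smallskip
\item[\textup{(2)}] if $\varphi_{p,\eps}(F_-)\neq0$, then $|A_p(\eps)|\geq\dfrac{m-k}{m+k+2}\cdot\dfrac pN$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $J=(m-2)N$. We seek $F_+$ with $\deg_xF_+<E$ and $\deg_wF_+<m$ such that
\[
\psi(D^rF_+)=0,\qquad0\leq r<J.
\]
There are $mNE$ unknown coefficients. Each $\psi(D^rF_+)$ has degree less than $E+kJ+m\leq E+2kJ$, so there are at most $J(E+2kJ)\leq(m-1)NE$ equations. By inequality~\eqref{eq:normD2}, their coefficients have absolute value at most $e^{O(m^2J)}=e^{O(E)}$. Lemma~\ref{lem:Siegel} gives a nonzero solution with $\log\|F_+\|\ll mE$.

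The polynomial $f$ has no zero in $A_p(\eps)$, and $J<p$. By Lemma~\ref{lem:mult}, $\varphi(F_+)$ vanishes to order at least $J$ at each point of $A_p(\eps)$. Its degree is less than $E+(m-1)p+k(p+1)/2\leq(m+k)p$, and (1) follows.

(2) Now let $J=(m+k+2)N$. We seek an operator $L=\sum_{0\leq r<J}b_r(x)D^r$, with $b_r\in\Z[x]$ of degree less than $E$, such that
\begin{equation}\label{eq:annihilate}
L(x^jv_S)=0\qquad\text{for all $S$ and }0\leq j<m+k.
\end{equation}
There are $(m+k+2)NE$ unknown coefficients. Each $L(x^jv_S)$ equals $v_S$ times a polynomial in $x$ of degree less than $E+2kJ$. Since $2k(m+k)(m+k+2)\leq m^3$, the number of equations is at most
\[
(m+k)N(E+2kJ)\leq(m+k+1)NE.
\]
Their coefficients again have absolute value at most $e^{O(E)}$. Lemma~\ref{lem:Siegel} gives a solution with the $b_r$ not all zero and $\|b_r\|\leq e^{O(mE)}$. Let $\rho$ be the largest index with $b_\rho\neq0$.

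Put $\Omega_0=\prod_{i=1}^k(v_i+x+i)$ and $\Omega_{r+1}=(w-x)D\Omega_r+2(r+1)f\Omega_r$. In $B[(w-x)^{-1}]$ we have $D^r\big(\Omega_0/(w-x)\big)=\Omega_r/(w-x)^{r+1}$. Define
\[
F_-=(w-x)^{\rho+1}L\bigg(\frac{\Omega_0}{w-x}\bigg)=\sum_{r=0}^\rho b_r\Omega_r(w-x)^{\rho-r}\in B.
\]
This element is nonzero, because $\psi(F_-)=2^k\rho!\,(2f)^\rho f\,b_\rho$. Induction gives $\deg_x\Omega_r\leq k(r+1)$ and $\log\|\Omega_r\|\ll m^2(r+1)$ for $r<J$. Hence $\deg_xF_-\leq E+kJ\leq2E$ and $\log\|F_-\|\ll mE$.

Let $\overline L=\sum_r b_r(2f\partial_x)^r$, acting on $\F_p(x)$, and let
\[
\omega=\frac{\varphi(\Omega_0)}{x^p-x}.
\]
Then $\varphi(F_-)=(x^p-x)^{\rho+1}\overline L\omega$, so the hypothesis of (2) says that $\overline L\omega\neq0$. The value of $\varphi(\Omega_0)$ at $a\in\F_p$ is
\[
\prod_{i=1}^k(a+i)\bigg(1+\eps_i\bigg(\frac{a+i}p\bigg)\bigg),
\]
which is zero unless $a\in A_p(\eps)$. So the finite poles of $\omega$ are simple and lie in $A_p(\eps)$. Consequently, the denominator of $\overline L\omega$ has degree at most $J|A_p(\eps)|$.

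Next we examine $\overline L\omega$ at infinity. The degree of a rational function will mean the degree of its numerator minus that of its denominator. Summing a geometric progression gives
\[
\omega=\sum_{j=0}^{m-1}x^{-p(j+1)}\varphi(x^j\Omega_0)+x^{m-pm}\omega.
\]
The operator $\overline L$ commutes with multiplication by $x^{-p}$, and it kills $\varphi(x^j\Omega_0)$ for $j<m$ by~\eqref{eq:annihilate}. Thus $\overline L\omega=\overline L(x^{m-pm}\omega)$. We have $\deg\omega\leq(k-1)p$, and $\overline L$ raises degrees by at most $E+kJ$. Since $m+E+kJ\leq2E<p$, it follows that
\[
\deg\overline L\omega\leq m-pm+(k-1)p+E+kJ\leq-(m-k)p.
\]
Therefore $J|A_p(\eps)|\geq(m-k)p$, which proves (2).
\end{proof}

\subsection{Primes at which the auxiliary polynomials vanish}

\begin{proposition}\label{prop:bad2}
Let $F\in B$ be nonzero, with $\deg_xF\leq2E$ and $\log\|F\|\ll mE$. The number of primes $p>Q$ such that $\varphi_{p,\eps}(F)=0$ for some $\eps$ is $O(m^3NE^2/Q+mE)$.
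\end{proposition}
\begin{proof}
We discard the $O(mE)$ primes that divide every coefficient of $F$. Let $p>Q$ be another prime, with $\varphi(F)=0$ for some $\eps$. Let $Y\subset\PP^k$ be the scheme over $\cO_p$ defined by
\[
\frac{v_i^2}{w+i}-\frac{v_1^2}{w+1}=(i-1)v_0^2,\qquad2\leq i\leq k.
\]
The chart $v_0=1$ has coordinate ring $B\otimes_{\Z[w]}\cO_p$, where $x=v_1^2/(w+1)-1$. As $p>k$, at most one coordinate vanishes at any point of either fiber. By the Jacobian criterion, the fibers are smooth complete intersection curves of degree $N/2$. In particular, they are geometrically integral and projectively normal, with canonical bundle $\cO(k-3)$. Projective normality shows that $H^0(Y_\ell,\cO(n))$ has the basis
\begin{equation}\label{eq:basis}
\{x^jv_S:2j+|S|\leq n\}.
\end{equation}

For $j\leq E$ we have $\deg_xD^jF\leq(k+2)E\leq mE$. So $F,DF,\ldots,D^EF$ may be viewed as sections of $\cL=\cO(3mE)$, whose positive powers have no higher cohomology on the fibers. Let $Z$ be their scheme of common zeros. The fiber $Z_p$ is finite because $F$ is nonzero on $Y_p$.

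The map $\varphi$ induces a surjection $B\otimes_{\Z[w]}K_p\to\F_p(x)$ which carries $K_p$ onto $\F_p(x^p)$. Its kernel is a closed point $P$ of degree $p$, at which $f$ does not vanish. Since $\varphi(D^jF)=0$ for every $j$, we have $P\in Z_p$.

Suppose that $P$ lies in the closure of $R\in Z_0$. Then $R$ lies in the affine chart and $f(R)\neq0$. Hence $x$ is unramified at $R$, and $D=2f\partial_x$ lowers each positive order of vanishing at $R$ by exactly one. It follows that $F$ vanishes at $R$ to order greater than $E$. But $F$ is also a nonzero section of $\cO(5E)$, so its divisor of zeros has degree $5EN/2$. Thus $\deg R<5N/2<p$, and alternative (a) of Proposition~\ref{prop:jump} fails. We conclude that $c_p-c_0\geq p$.

In the bases~\eqref{eq:basis}, the map~\eqref{eq:map} is given by a matrix over $\Z[w]$ that does not depend on $p$ or $\eps$. It has $O(mNE)$ rows, and its columns are the expansions of the elements $x^iv_SD^jF$. By inequality~\eqref{eq:normD2}, each of these has norm at most $((k+1)!)^2\|D^jF\|\leq e^{O(m^2E)}$. Lemma~\ref{lem:rank} gives $\sum_p p\log p\ll m^3NE^2$, where $p$ runs over the primes under consideration, and the proposition follows.
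\end{proof}

\subsection{Proofs of Theorems~\ref{thm:pattern} and~\ref{thm:occur}}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
Apply Proposition~\ref{prop:bad2} to $F_+$ and $F_-$. This removes $O(m^9N^3/Q+m^4N)$ primes. For every other prime $p>Q$, Proposition~\ref{prop:aux2} gives
\[
1-\frac{2k+2}{m+k+2}\leq\frac{N|A_p(\eps)|}{p}\leq1+\frac{k+2}{m-2}
\]
for all $\eps$. Both $(2k+2)/(m+k+2)$ and $(k+2)/(m-2)$ are at most $3k/m$, since $k\geq2$ and $m\geq8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
The case $k=1$ is trivial. Let $Q$ be large in terms of $\eta$, and put $m=\lceil Q^{\eta/9}\rceil$. For each $k$ with $2\leq k\leq(2/3-\eta)\log_2(2Q)$, the hypotheses of Theorem~\ref{thm:precise} hold, and the number of exceptional primes is
\[
\ll Q^{\eta}Q^{2-3\eta}Q^{-1}+Q^{2/3}\ll Q^{1-2\eta}.
\]
Summing over $k$ leaves $O_\eta(Q^{1-\eta})$ exceptions in $(Q,2Q]$. For the other primes in this interval, the relative error is at most $3k/m\ll_\eta p^{-\eta/10}$. It remains to sum over dyadic intervals.
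\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:occur}]
We take $m=4k$ in Theorem~\ref{thm:precise}. Every pattern of length $k$ then occurs modulo each prime $p>Q$, with $O(k^98^k/Q+k^42^k)$ exceptions, provided that $Q\geq128k^32^k$.

(1) For large $Q$, let $k$ be the largest integer with $2^k\leq(2Q)^{2/3}/(\log Q)^4$. There are then $O(Q/(\log Q)^3)$ exceptions in $(Q,2Q]$. For the other primes in this interval, all patterns of length $k$ occur, and hence so do all shorter patterns.

(2) Take $Q=128k^{9/2}2^{3k/2}$, and count every prime up to $Q$ as an exception.
\end{proof}

\end{document}
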